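\documentclass[a4paper,10pt,leqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defi}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{exe}[theorem]{Example}
\numberwithin{equation}{section}

\title[Diffusive estimates under polynomial growth]{Sharp diffusive estimates for random walks on arbitrary graphs and manifolds of polynomial growth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Random walks on graphs; volume growth; mean square displacement; Varopoulos--Carne bound}
\subjclass[2020]{60J10; 05C81; 58J65}

\begin{document}

\begin{abstract}
We study reversible random walks on graphs about which nothing is assumed, except that the balls around one vertex have volume $O(R^d)$. We prove that the logarithmic average of $|X_n|^2/n$ is asymptotically at most $d$, in mean and almost surely. Thus the walk is at most diffusive on most scales. The constant is optimal, and no stationarity is needed. We also characterize, up to a constant factor, the nondecreasing functions that can bound the mean square displacement from below on such a graph, or on a subgraph of $\Z^2$. A corresponding upper estimate is obtained for Brownian motion on complete manifolds.
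\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the validity of the diffusive estimate
\begin{equation}\label{diff}
\E|X_n|^2\le Cn,
\end{equation}
where $(X_n)$ is the random walk on a connected, locally finite graph $G$, started at a vertex $o$, and $|x|$ is the graph distance between $o$ and $x$. The only information on $G$ is that the volume of the balls centered at $o$ grows at most polynomially.

Estimate \eqref{diff} holds on $\Z^d$ and on all groups of polynomial growth \cite{HS}. If the heat kernel satisfies an upper bound that matches the volume growth, a diffusive bound follows from Nash's entropy method; see \cite{Nash}, \cite{Bar}. Recent results in the same direction assume nonnegative Ollivier curvature \cite{BHM}, \cite{Zhou}. Under a volume bound alone, the inequality of Varopoulos \cite{Var} and Carne \cite{Carne} gives only
\begin{equation}\label{VC}
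\E|X_n|^2\le Cn\log n\qquad(n\ge2).
\end{equation}
The same logarithm appears in the upper escape rates of \cite{HQ}, \cite{HuS}, and in the lower bounds for return probabilities of \cite{LP}, \cite{CG}.

Kesten \cite{Kes} proved a diffusive bound, for the Euclidean distance, on percolation clusters, and asked whether it holds on every subgraph of $\Z^d$. Barlow and Perkins \cite{BP} showed that it does not: on a suitable subgraph of $\Z^2$, the order of \eqref{VC} is attained along a sequence of times.

\smallskip

The closest result to ours is due to Ganguly, Lee and Peres \cite{GLP}, who were motivated by the Liouville theorems of \cite{BDKY}. They consider a \emph{stationary} random rooted graph, that is, one whose law is unchanged when the root is moved by one step of the walk. They show that:
\begin{itemize}
\item[$(a)$] if the graph has annealed polynomial growth, then for every $\eps>0$ there are a constant $C$ and an infinite deterministic sequence of times, at each of which \eqref{diff} holds with probability at least $1-\eps$;
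\item[$(b)$] even for stationary graphs of almost sure polynomial growth, the walk may be superdiffusive along another sequence of times.
\end{itemize}
Their proof of $(a)$ combines Hilbert space embeddings at many scales with the mass transport principle, and so relies on stationarity.

These works leave a basic question, which to our knowledge has remained open. Can the walk on a deterministic graph of polynomial growth be superdiffusive at \emph{all} large times? More generally, how often, and by how much, can \eqref{diff} fail? We answer both questions. Precise statements are given in the next subsection, and their consequences are discussed in the one after it.

\subsection{Main results}
A \emph{network} is a connected, locally finite graph $G$ with at least one edge, endowed with conductances $c(x,y)=c(y,x)$ that are positive exactly on the edges. Loops are allowed. We set
\[
\pi(x):=\sum_yc(x,y),\qquad P(x,y):=\frac{c(x,y)}{\pi(x)},\qquad V(R):=\frac1{\pi(o)}\sum_{|x|\le R}\pi(x).
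\]
The walk $(X_n)$ has transition matrix $P$; unit conductances give the simple random walk. We write $\E_x$ for the expectation when $X_0=x$, and $\E$, $\PP$ when $X_0=o$. The main object is
\[
S_N:=\sum_{n=1}^N\frac{|X_n|^2}{n^2}.
\]
Thus $S_N/\log N$ is the logarithmic average of $|X_n|^2/n$. We work under one of the following two hypotheses, in which $d>0$ and $C_0>0$ are real numbers.

\smallskip
\textbf{H1.} $G$ is a network, and $V(R)\le C_0R^d$ for all $R\ge1$.

\smallskip
\textbf{H2.} $M$ is a complete, connected, noncompact Riemannian manifold without boundary, $o\in M$, and the Riemannian volume $\mu$ satisfies $\mu(B(o,R))\le C_0R^d$ for all $R\ge1$.

\begin{rem}
Both conditions involve a single center. We assume no lower volume bound, no doubling property and no bound on degrees or curvature.
\end{rem}

\begin{theorem}\label{thm1}
Assume {\bf H1}. Then, as $N\to\infty$:
\begin{itemize}
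\item[(i)] $\E S_N\le d\log N+O(\sqrt{\log N})$;
\item[(ii)] for every $a>d$, $\ \PP(S_N\ge a\log N)\le N^{-\frac{(a-d)^2}{8a}+o(1)}$;
\item[(iii)] almost surely, $\ \limsup_{N\to\infty}S_N/\log N\le d$;
\item[(iv)] $\sum_{n=1}^Nn^{-2}\,\E\max_{k\le n}|X_k|^2=O(\log N)$.
\end{itemize}
\end{theorem}

The constant $d$ in (i) is attained for every $d>0$ (Example \ref{exe1}). The next theorem shows that, up to constants, Theorem \ref{thm1} contains the only obstruction to fast displacement, already among subgraphs of the plane lattice.

\begin{theorem}\label{thm2}
Let $\Psi:\{1,2,\dots\}\to[0,\infty)$ be nondecreasing. The following are equivalent.
\begin{itemize}
\item[(A)] There are $\kappa>0$ and a network satisfying {\bf H1} for some $d$, on which $\E\max_{k\le n}|X_k|^2\ge\kappa\Psi(n)$ for all $n\ge1$.
\item[(B)] There are $\kappa>0$ and a subtree of $\Z^2$, rooted at the origin, on which the simple random walk satisfies $\E\|X_n\|^2\ge\kappa\Psi(n)$ for all $n\ge1$. Here $\|\cdot\|$ is the Euclidean norm.
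\item[(C)] $\displaystyle\sum_{n=1}^N\frac{\Psi(n)}{n^2}=O(\log N)$ as $N\to\infty$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{thm3}
Assume {\bf H2}. Let $(X_t)$ be the diffusion with generator $\frac12\Delta$ started at $o$, let $r:=\operatorname{dist}(o,\cdot)$, and set
\[
\Sigma_T:=\int_1^T\frac{r(X_t)^2}{(t+1)^2}\,dt.
\]
There is $C\ge1$ such that, for all $T\ge1$ and $0<\beta\le\frac12$,
\begin{equation}\label{expM}
\E\exp\Big\{\frac{\beta(1-\beta)}2\,\Sigma_T\Big\}\le\big(CT^{d/2}\big)^\beta.
\end{equation}
Consequently $\E\Sigma_T\le d\log T+2\log C$, and $\limsup_{T\to\infty}\Sigma_T/\log T\le d$ almost surely.
\end{theorem}

The exponent of $T$ in \eqref{expM} is exactly that of $\mathbb R^d$, for every $\beta$ (Example \ref{exe1}).

The tools of the proofs are classical. On graphs we use the decomposition into a forward and a backward martingale, which goes back to Kesten \cite{Kes} and Lyons and Zheng \cite{LZ}. Its discrete form appears in \cite{NPSS} and \cite{GLP}, and related arguments yield volume criteria \cite{Tak} and Carne's bound \cite{Pey}. On manifolds we use an $L^q$ version of the weighted energy estimates of Gaffney, Aronson and Davies; see \cite[Chapter 12]{Gri}. What is new is to apply these tools to the space-time function $|x|^2/n$ on the whole interval $[1,N]$ at once. Reversing time costs the volume of one ball. In \eqref{VC} this cost is paid again at each time, whereas here it is paid once and shared among about $\log N$ scales.

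\subsection{Applications}
Recall that the upper logarithmic density of a set $\mathcal A$ of positive integers is
\[
\limsup_{N\to\infty}\frac1{\log N}\sum_{n\in\mathcal A,\ n\le N}\frac1n.
\]

\begin{cor}\label{cor1}
Assume {\bf H1} and let $A>0$. The set $\{n:\E|X_n|^2>An\}$ has upper logarithmic density at most $d/A$, and almost surely so does the set $\{n:|X_n|^2>An\}$. In particular,
\[
\liminf_{n\to\infty}\frac{\E|X_n|^2}n\le d.
\]
\end{cor}

Every connected subgraph of $\Z^d$ satisfies {\bf H1}. Hence the answer to Kesten's question, negative at exceptional times, is positive at most times, even for the intrinsic distance.

\begin{cor}\label{cor2}
Let $(G,o)$ be a random rooted simple graph, connected, locally finite and with at least one edge. Let $\mathbf E$ denote the average over both the graph and its simple random walk. Suppose that
\begin{equation}\label{ann}
\mathbf E\log\#\{x:|x|\le R\}\le d\log R+C_0\qquad\text{for all }R\ge1.
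\end{equation}
Then
\[
\limsup_{N\to\infty}\frac1{\log N}\sum_{n=1}^N\frac{\mathbf E|X_n|^2}{n^2}\le4d.
\]
In particular, $\mathbf E|X_n|^2\le(4d+1)n$ for infinitely many $n$.
\end{cor}

Condition \eqref{ann} is the weakly annealed polynomial growth of \cite{GLP}. By Markov's inequality, Corollary \ref{cor2} implies statement $(a)$ above, which is \cite[Theorem 1.4]{GLP}. It also removes the stationarity assumption and bounds the annealed second moment itself.

\begin{cor}\label{cor3}
Assume {\bf H1} and let $0<\eps<1$. For all $n$ outside a set of upper logarithmic density at most $\eps$,
\[
P^{2n}(o,o)\ge\frac1{4C_0}\Big(\frac{\eps}{2dn}\Big)^{d/2}.
\]
\end{cor}

For comparison, the bound that holds at all times under {\bf H1} is of order $(n\log n)^{-d/2}$; see \cite{LP}, \cite{CG}.

\begin{rem}
In Corollary \ref{cor1}, logarithmic density cannot be replaced by natural density. Moreover, it may happen that the exceptional set has positive logarithmic density for every $A$. See Example \ref{exe2}.
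\end{rem}

Section \ref{sec2} collects the martingale estimates, which are valid on every network. Theorems \ref{thm1}, \ref{thm2} and \ref{thm3} are proved in Section \ref{sec3}. The corollaries and the examples occupy Section \ref{sec4}.

\section{Auxiliary results}\label{sec2}

Throughout this section $G$ is an arbitrary network.

\begin{defi}\label{def}
Given $f:G\to\mathbb R$, set $g:=f+Pf$. The \emph{forward} and \emph{backward increments} of $f$ along the walk are
\[
\xi_k:=f(X_k)-Pf(X_{k-1}),\qquad \eta_k:=f(X_{k-1})-Pf(X_k).
\]
We say that $\ell:G\to[0,\infty)$ \emph{controls} $f$ if, for every $x$, the values of $f$ at the neighbors of $x$ lie in an interval of length $2\ell(x)$.
\end{defi}

Directly from the definition,
\begin{equation}\label{dec}
\xi_k-\eta_k=g(X_k)-g(X_{k-1}).
\end{equation}

\begin{lemma}\label{rev}
Let $N\ge1$, let $F\ge0$ be a function on paths of length $N$, and let $\phi\ge0$ be a function on $G$. Then
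\[
\E\big[F(X_N,\dots,X_0)\,\phi(X_N)\big]\le\frac1{\pi(o)}\sum_{|x|\le N}\pi(x)\phi(x)\,\E_x\big[F(X_0,\dots,X_N)\big].
\]
\end{lemma}

\begin{proof}
The weight $\pi(x_0)\prod_{k=1}^NP(x_{k-1},x_k)$ does not change when the path is reversed. Hence the left-hand side equals
\[
\frac1{\pi(o)}\sum_{|x|\le N}\pi(x)\phi(x)\,\E_x\big[F(X_0,\dots,X_N)\,\mathbf 1_{\{X_N=o\}}\big].
\]
It remains to drop the indicator.
\end{proof}

\begin{lemma}\label{mart}
Suppose that $\ell$ controls $f$. For all real numbers $w_1,\dots,w_N$, all $x\in G$ and all $\phi\ge0$,
\begin{align}
\label{fw}&\E_x\exp\Big\{\sum_{k=1}^Nw_k\xi_k-\frac12\sum_{k=1}^Nw_k^2\,\ell(X_{k-1})^2\Big\}\le1,\\
\label{bw}&\E\Big[\exp\Big\{\sum_{k=1}^Nw_k\eta_k-\frac12\sum_{k=1}^Nw_k^2\,\ell(X_k)^2\Big\}\,\phi(X_N)\Big]\le\frac1{\pi(o)}\sum_{|y|\le N}\pi(y)\phi(y).
\end{align}
\end{lemma}

\begin{proof}
Hoeffding's lemma \cite{Hoe} states that a centered random variable $\xi$ with values in an interval of length $2\ell$ satisfies $\E e^{w\xi}\le e^{w^2\ell^2/2}$. Therefore
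\begin{equation}\label{hoe}
\E_x\big[e^{w\xi_k}\mid X_0,\dots,X_{k-1}\big]\le e^{w^2\ell(X_{k-1})^2/2},
\end{equation}
and \eqref{fw} follows by induction on $N$. Next, $\eta_k$ is the $(N-k+1)$-th forward increment of the path $(X_N,\dots,X_0)$, and the corresponding step starts from $X_k$. So \eqref{bw} follows from Lemma \ref{rev} and from \eqref{fw} with the weights in reverse order.
\end{proof}

The following lemma is the main step of the paper. Define
\begin{equation}\label{Z}
Z_N:=\frac1{\pi(o)}\sum_{|x|\le N}\pi(x)\exp\Big\{-\frac{|x|(|x|-1)}{4N}\Big\},
\end{equation}
and note that $1\le Z_N\le V(N)$.

\begin{lemma}\label{key}
For all $N\ge1$ and $0<\beta\le\frac12$,
\begin{equation}\label{keyeq}
\E\exp\Big\{\frac{\beta(1-\beta)}2\big(S_N-6\sqrt{S_N}-3\big)\Big\}\le Z_N^\beta.
\end{equation}
\end{lemma}

\begin{proof}
Take $f(x)=|x|^2/2$. If $|x|\ge1$, the values of $f$ at the neighbors of $x$ lie between $(|x|-1)^2/2$ and $(|x|+1)^2/2$. If $x=o$, they lie in $[0,\frac12]$. Hence $f$ is controlled by $\ell(x)=(|x|^2+1)^{1/2}$, and
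\begin{equation}\label{g}
g(x)\ge|x|(|x|-1)\ge0,\qquad g(o)\le\tfrac12.
\end{equation}
Set
\[
A:=\sum_{k=1}^N\frac{\xi_k}k,\qquad B:=\sum_{k=1}^N\frac{\eta_k}k,\qquad Q:=S_N+2.
\]
Since $X_0=o$ and $\sum_{k\ge1}k^{-2}<2$, we have
\begin{equation}\label{Q}
\sum_{k=1}^N\frac{\ell(X_{k-1})^2}{k^2}\le Q,\qquad\sum_{k=1}^N\frac{\ell(X_k)^2}{k^2}\le Q.
\end{equation}

We first bound $A-B$ from below. By \eqref{dec} and summation by parts,
\[
A-B=\sum_{k=1}^N\frac{g(X_k)}{k(k+1)}+\frac{g(X_N)}{N+1}-g(o).
\]
For $0\le m\le k$,
\[
\frac{m(m-1)}{k(k+1)}=\frac{m^2}{k^2}-\frac{m^2}{k^2(k+1)}-\frac m{k(k+1)}\ge\frac{m^2}{k^2}-\frac{2m}{k^2}.
\]
We use this with $m=|X_k|$. The Cauchy--Schwarz inequality gives $2\sum_{k\le N}|X_k|/k^2\le3\sqrt{S_N}$. Together with \eqref{g}, this yields
\begin{equation}\label{AB}
A-B\ge S_N-3\sqrt{S_N}-\frac12+h(X_N),\qquad\text{where }h(x):=\frac{|x|(|x|-1)}{2N}.
\end{equation}

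Now let
\[
U_1:=\exp\Big\{\beta A-\frac{\beta^2}2Q\Big\},\qquad
U_2:=\exp\Big\{-(1-\beta)B-\frac{(1-\beta)^2}2Q-(1-\beta)h(X_N)\Big\}.
\]
By \eqref{Q} and \eqref{fw} with $w_k=\beta/k$, we have $\E U_1\le1$. By \eqref{Q} and \eqref{bw} with $w_k=-(1-\beta)/k$ and $\phi=e^{-(1-\beta)h}\le e^{-h/2}$, we have $\E U_2\le Z_N$. Hence H\"older's inequality gives $\E\big[U_1^{1-\beta}U_2^\beta\big]\le Z_N^\beta$. On the other hand, by \eqref{AB},
\[
U_1^{1-\beta}U_2^\beta=\exp\Big\{\beta(1-\beta)\Big(A-B-\frac Q2-h(X_N)\Big)\Big\}
\ge\exp\Big\{\frac{\beta(1-\beta)}2\big(S_N-6\sqrt{S_N}-3\big)\Big\}.\qedhere
\]
\end{proof}

\begin{cor}\label{mean}
For all $N\ge1$,
\begin{equation}\label{meaneq}
\sqrt{\E S_N}\le\sqrt{2\log Z_N}+7.
\end{equation}
\end{cor}

\begin{proof}
Apply Jensen's inequality in \eqref{keyeq}, take logarithms, divide by $\beta$ and let $\beta\to0$. With $y:=\sqrt{\E S_N}\ge\E\sqrt{S_N}$ we obtain $y^2-6y-3\le2\log Z_N$. Thus $y\le3+\sqrt{12+2\log Z_N}$, which implies \eqref{meaneq}.
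\end{proof}

\begin{lemma}\label{max}
There is an absolute constant $C$ such that, for all $J\ge1$,
\[
\sum_{j=0}^J2^{-j}\,\E\max_{k\le2^j}|X_k|^2\le C\big(J+\log V(2^J)\big).
\]
\end{lemma}

\begin{proof}
This time take $f(x)=|x|$. It is controlled by $\ell\equiv1$, and $\big|g(x)-2|x|\big|\le1$. For $0\le i<J$ define
\[
A_i:=\max_{2^i\le n\le2^{i+1}}\Big|\sum_{k=2^i+1}^n\xi_k\Big|,\qquad
B_i:=\max_{2^i\le n\le2^{i+1}}\Big|\sum_{k=n+1}^{2^{i+1}}\eta_k\Big|.
\]
By \eqref{dec}, $|g(X_n)-g(X_{2^i})|\le A_i+2B_i$ whenever $2^i\le n\le2^{i+1}$. Since $g(X_1)\le3$, it follows that
\begin{equation}\label{chain}
\max_{k\le2^j}|X_k|\le2+\sum_{i<j}(A_i+B_i)\qquad(0\le j\le J).
\end{equation}

Consider any block of $m$ consecutive forward increments, and let $D$ be the largest modulus of its partial sums. Condition on the walk up to the beginning of the block. By \eqref{hoe} and the maximal inequality for nonnegative supermartingales, the event $D\ge s$ has conditional probability at most $2e^{-s^2/(2m)}$. So the conditional expectation of $\exp\{D^2/(4m)\}$ is at most $1+2\int_0^\infty e^{-u}\,du=3$.

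The $A_i$ are variables of this type for disjoint blocks of the walk. The $B_i$ are variables of this type for disjoint blocks of the reversed path $(X_{2^J},\dots,X_0)$. By successive conditioning, and by Lemma \ref{rev} with $\phi\equiv1$ in the second case,
\[
\E\exp\Big\{\sum_{i<J}\frac{A_i^2}{2^{i+2}}\Big\}\le3^J,\qquad
\E\exp\Big\{\sum_{i<J}\frac{B_i^2}{2^{i+2}}\Big\}\le3^J\,V(2^J).
\]
Jensen's inequality then gives
\begin{equation}\label{blocks}
\sum_{i<J}2^{-i}\,\E\big(A_i^2+B_i^2\big)\le8J\log3+4\log V(2^J).
\end{equation}
Finally, by Young's convolution inequality, any numbers $y_i\ge0$ satisfy
\[
\sum_{j\le J}2^{-j}\Big(\sum_{i<j}y_i\Big)^2\le\Big(\sum_{m\ge1}2^{-m/2}\Big)^2\sum_{i<J}2^{-i}y_i^2.
\]
Taking $y_i=A_i+B_i$ and using \eqref{chain} and \eqref{blocks}, we obtain the lemma.
\end{proof}

\section{Proof of Theorems \ref{thm1}, \ref{thm2} and \ref{thm3}}\label{sec3}

\begin{proof}[Proof of Theorem \ref{thm1}]
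We first estimate $Z_N$. If $s:=|x|/\sqrt N$, then $|x|(|x|-1)/N\ge s^2-s\ge s-1$. Splitting the sum \eqref{Z} according to $j-1\le s<j$ and using {\bf H1}, we find
\begin{equation}\label{Zest}
Z_N\le2\sum_{j\ge1}e^{-j/4}\,V(j\sqrt N)\le C_1N^{d/2},
\end{equation}
where $C_1$ depends only on $C_0$ and $d$. Statement (i) follows from \eqref{meaneq} and \eqref{Zest}.

Let $a>d$. The function $s\mapsto s-6\sqrt s-3$ is increasing for $s\ge9$. By Markov's inequality, \eqref{keyeq} and \eqref{Zest}, for each fixed $\beta\in(0,\frac12]$ we have
\[
\PP(S_N\ge a\log N)\le N^{\frac{\beta d}2-\frac{\beta(1-\beta)a}2+o(1)}.
\]
The choice $\beta=(a-d)/(2a)$ gives (ii).

By (ii) and the Borel--Cantelli lemma, almost surely $S_{2^j}<a\log2^j$ for all large $j$. Since $S_N$ is nondecreasing in $N$, we get $\limsup S_N/\log N\le a$. Letting $a$ decrease to $d$ along a sequence proves (iii).

Statement (iv) follows from Lemma \ref{max} and {\bf H1}, because $\sum_{2^{j-1}<n\le2^j}n^{-2}\le2^{1-j}$.
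\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
A subtree of $\Z^2$ satisfies {\bf H1} with $d=2$, and on it $\|x\|\le|x|$. Hence (B) implies (A). By Theorem \ref{thm1}(iv), (A) implies (C).

Now assume (C). Replacing $\Psi(n)$ by $\max\{\Psi(n),n\}$, we may suppose that $\Psi(n)\ge n$. We shall build a tree that branches quickly at the scales where $\Psi(n)/n$ is large.

\smallskip
\emph{Step 1: the branching rates.} For $j\ge0$ set
\[
t_j:=\min\{n\ge1:\Psi(n)\ge4^j\}\le4^j,\qquad a_j:=\frac{4^j}{t_j}\ge1.
\]
We have $1/t_j\le4\sum_{t_j\le n<2t_j}n^{-2}$, and $\Psi(n)\ge4^j$ for each $n$ in this sum. Moreover, the sum of all the powers $4^j$ not exceeding $\Psi(n)$ is at most $\frac43\Psi(n)$. Therefore, by (C),
\begin{equation}\label{aj}
\sum_{j\le J}a_j\le\frac{16}3\sum_{n\le2\cdot4^J}\frac{\Psi(n)}{n^2}\le C(J+1)\qquad(J\ge0).
\end{equation}
For $\eps\in(0,1)$ define
\[
D_i:=\eps\sum_{j\ge i}2^{i-j}a_j>0.
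\]
By \eqref{aj}, which in particular gives $a_j\le C(j+1)$,
\[
\sum_{i\le J}D_i\le\eps\Big(2\sum_{j\le J}a_j+\sum_{j>J}2^{J+1-j}a_j\Big)\le C'\eps(J+1).
\]
We fix $\eps$ so small that
\begin{equation}\label{Di}
\sum_{i\le J}D_i\le\frac{J+1}4\qquad\text{for all }J\ge0.
\end{equation}
Let $L$ be the continuous function on $[0,\infty)$ with $L(0)=0$ and with slope $s_i:=2^{-i}D_i$ on $[2^i-1,2^{i+1}-1]$. By \eqref{Di},
\begin{equation}\label{L}
L(2^{i+1}-1)\le\frac{i+1}4,\qquad s_i\le\frac{(i+1)2^{-i}}4\le\frac14.
\end{equation}
Put $c_k:=2^{\lfloor L(k)\rfloor}$, so that $c_0=1$ and $c_k/c_{k-1}\in\{1,2\}$. Let $\mathcal T$ be the tree whose root has one child, and in which every vertex at level $k\ge1$ has $c_k/c_{k-1}$ children. Exactly $c_k$ edges join level $k$ to level $k+1$.

\smallskip
\emph{Step 2: embedding in $\Z^2$.} Call $k$ a branching level if $c_k=2c_{k-1}$. We claim that consecutive branching levels $k<k'$ satisfy $k'\ge k+c_k$. Indeed, $L(k')-L(k-1)>1$. Choose $i$ with $2^i\le k<2^{i+1}$. By \eqref{L}, $c_k\le2^{(i+1)/4}$, and the slope of $L$ on $[k-1,\infty)$ is at most $(i+1)2^{-i}/4$. If $k'\le k+c_k-1$, we would get
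\[
L(k')-L(k-1)\le\tfrac14(i+1)\,2^{-i+(i+1)/4}<1,
\]
a contradiction.

We assign a height $y$ to each vertex, and place a vertex of level $k$ and height $y$ at the point $(k-y,y)$. Up to the first branching level all heights are $0$. Suppose that at a branching level $k$ the heights are $0,2,\dots,c_k-2$. Give the two children of the vertex of height $y$ the heights $y$ and $y+1$. Then level $k+1$ carries the heights $0,1,\dots,c_k-1$; label each branch by this height.

In the $h$-th of the next $c_k-1$ steps, raise by one the branches with label at least $h$, and keep the others at the same height. The branches remain disjoint, and at level $k+c_k$ their heights are $0,2,\dots,2c_k-2$. By the claim, no branching occurs during these steps. We keep the heights constant until the next branching level, and repeat.

In this way $\mathcal T$ becomes a subtree of $\Z^2$ all of whose edges point north or east. In particular $|x|$ is the $\ell^1$ norm of $x$, so that $\|x\|^2\ge|x|^2/2$.

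\smallskip
\emph{Step 3: the speed of the walk.} On $\mathcal T$, the process $|X_n|$ is the birth and death chain with conductance $c_k$ between $k$ and $k+1$. It is a submartingale, because $c_k$ is nondecreasing. The mean time to go from $k$ to $k+1$ is
\[
1+\frac2{c_k}\sum_{l<k}c_l\le4\sum_{l\le k}2^{L(l)-L(k)}.
\]
Let $q_i:=\sum_{h\ge0}2^{-s_ih}\le1+2/s_i\le3/s_i$. For $k=2^i-1+h$ with $0\le h<2^i$, the last sum over $l$ is at most $q_i+2^i2^{-s_ih}$. Summing over $h$, we see that the mean time to go from $2^i-1$ to $2^{i+1}-1$ is at most
\[
8\cdot2^iq_i\le24\,\frac{4^i}{D_i}.
\]
Fix an integer $m$ with $2^m\ge96/\eps$. For $j\ge m$, let $\tau_j$ be the hitting time of level $2^{j-m+1}-1$. For $i\le j$ we have $D_i\ge\eps2^{i-j}a_j$, that is, $4^i/D_i\le2^{i-j}t_j/\eps$. Hence
\[
\E\tau_j\le\frac{24\,t_j}\eps\sum_{i\le j-m}2^{i-j}\le\frac{t_j}2.
\]
Given $n\ge4^m$, choose $j$ with $4^j\le\Psi(n)<4^{j+1}$. Then $j\ge m$ and $n\ge t_j$, so $\PP(\tau_j\le n)\ge\frac12$. By Doob's $L^2$ inequality,
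\[
\E|X_n|^2\ge\frac14\,\E\max_{k\le n}|X_k|^2\ge\frac{4^{j-m}}8\ge\frac{4^{-m}}{32}\,\Psi(n).
\]
Since $\E|X_n|^2>0$ for each of the finitely many remaining $n\ge1$, statement (B) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Let $p_t$ be the heat kernel of $\Delta$. The law of $X_1$ has density $\rho:=p_{1/2}(o,\cdot)$. We use two known facts. First, a complete manifold of polynomial volume growth is stochastically complete \cite[Chapter 11]{Gri}. Second, on any Riemannian manifold, $\int_Mp_t(o,\cdot)^2e^{r^2/(Dt)}\,d\mu$ is finite for all $t>0$ and $D>2$ \cite[Chapter 15]{Gri}. With $t=\frac12$ and $D=4$ this gives
\[
E_0:=\int_M\rho^2e^{r^2/2}\,d\mu<\infty.
\]

Fix $\beta\in(0,\frac12]$ and set
\[
q:=\frac1{1-\beta}\in(1,2],\qquad W:=\frac{\beta(1-\beta)}2\,\frac{r^2}{(t+1)^2},\qquad\phi:=\frac{\beta r^2}{t+1}.
\]
Since $|\nabla r|\le1$ almost everywhere,
\begin{equation}\label{HJ}
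\frac{|\nabla\phi|^2}{8\beta}+qW+\partial_t\phi\le\Big(\frac\beta2+\frac\beta2-\beta\Big)\frac{r^2}{(t+1)^2}=0.
\end{equation}
Let $\Omega\ni o$ be a smooth, relatively compact domain, with exit time $\tau_\Omega$. Let $u\ge0$ solve
\[
\partial_tu=\tfrac12\Delta u+Wu\quad\text{in }\Omega\times(1,\infty),\qquad u=0\quad\text{on }\partial\Omega\times(1,\infty),
\]
where $u(\cdot,1)\le\rho$ is the density at time $1$ of the diffusion killed on leaving $\Omega$. By the Feynman--Kac formula,
\begin{equation}\label{FK}
\int_\Omega u(\cdot,T)\,d\mu=\E\Big[e^{\beta(1-\beta)\Sigma_T/2};\ \tau_\Omega>T\Big].
\end{equation}

We claim that $F(t):=\int_\Omega u^qe^\phi\,d\mu$ satisfies $F(T)\le F(1)$. For $\delta>0$ let $\Theta(s):=(s+\delta)^q-q\delta^{q-1}s-\delta^q$. The Lipschitz function $\Theta'(u)e^\phi$ vanishes on $\partial\Omega$. Testing the equation with it and applying Young's inequality, we get
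\begin{align*}
\frac d{dt}\int_\Omega\Theta(u)e^\phi\,d\mu
&=\int_\Omega\Big(-\frac12\Theta''(u)|\nabla u|^2-\frac12\Theta'(u)\langle\nabla u,\nabla\phi\rangle+Wu\,\Theta'(u)+\Theta(u)\,\partial_t\phi\Big)e^\phi\,d\mu\\
&\le\int_\Omega\Big(\frac{(u+\delta)^q}{8\beta}|\nabla\phi|^2+Wu\,\Theta'(u)+\Theta(u)\,\partial_t\phi\Big)e^\phi\,d\mu.
\end{align*}
Here we used $\Theta'(u)^2/\Theta''(u)\le\frac q{q-1}(u+\delta)^q=(u+\delta)^q/\beta$. Integrate over $[1,T]$ and let $\delta\to0$. All the integrands are bounded, so the claim follows from \eqref{HJ}.

Since $\rho\,d\mu$ is a probability measure and $q-1=\beta/(1-\beta)\le1$, Jensen's inequality gives
\[
F(1)\le\int_M\big(\rho\,e^{r^2/2}\big)^{q-1}\rho\,d\mu\le E_0^{q-1}.
\]
Moreover $\phi(\cdot,T)/(q-1)\ge r^2/(4T)$. By H\"older's inequality and {\bf H2},
\[
\int_\Omega u(\cdot,T)\,d\mu\le F(T)^{1/q}\Big(\int_Me^{-r^2/(4T)}\,d\mu\Big)^\beta\le\big(CT^{d/2}\big)^\beta,
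\]
with $C\ge1$ independent of $\beta$, $T$ and $\Omega$. Let $\Omega$ exhaust $M$ in \eqref{FK}. By stochastic completeness and monotone convergence we obtain \eqref{expM}.

The bound on $\E\Sigma_T$ follows from Jensen's inequality, letting $\beta\to0$. The almost sure bound follows from Markov's inequality and the Borel--Cantelli lemma, exactly as in Theorem \ref{thm1}.
\end{proof}

\section{Proof of Corollaries \ref{cor1}, \ref{cor2} and \ref{cor3}}\label{sec4}

\begin{proof}[Proof of Corollary \ref{cor1}]
Let $\mathcal A:=\{n:\E|X_n|^2>An\}$. Then
\[
A\sum_{n\in\mathcal A,\ n\le N}\frac1n\le\E S_N,
\]
and Theorem \ref{thm1}(i) gives the bound on the density. The random set is treated in the same way, using Theorem \ref{thm1}(iii). If $A>d$ the density is less than $1$, so the complement of $\mathcal A$ is infinite. This proves the last assertion.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
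Let $b(R):=\#\{x:|x|\le R\}$. In a simple graph, a vertex with $|x|\le N$ has degree at most $b(N+1)$, and $\pi(o)\ge1$. Hence $Z_N\le V(N)\le b(N+1)^2$, and by \eqref{ann},
\[
\mathbf E\log Z_N\le2d\log(N+1)+2C_0.
\]
Apply \eqref{meaneq} to each realization of the graph. By Minkowski's inequality,
\[
\sqrt{\mathbf ES_N}\le\sqrt{4d\log(N+1)+4C_0}+7,
\]
and both conclusions follow.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor3}]
By Corollary \ref{cor1}, outside a set of upper logarithmic density at most $\eps$ we have $\E|X_n|^2\le dn/\eps$, and also $R:=\sqrt{2dn/\eps}\ge1$. For such $n$, Markov's inequality gives $\PP(|X_n|\le R)\ge\frac12$. By reversibility and the Cauchy--Schwarz inequality,
\[
P^{2n}(o,o)=\pi(o)\sum_x\frac{P^n(o,x)^2}{\pi(x)}\ge\frac{\PP(|X_n|\le R)^2}{V(R)}\ge\frac1{4C_0R^d}.\qedhere
\]
\end{proof}

We end with two examples. The first concerns the optimality of the constants, and the second the size of the set of superdiffusive times.

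\begin{exe}\label{exe1}
Let $d>0$, and consider $\{0,1,2,\dots\}$ with $o=0$ and $c(k,k+1)=(k+1)^{d-1}$. Then {\bf H1} holds, and
\[
\E\big[X_{n+1}^2-X_n^2\mid X_n=k\big]=d+O\Big(\frac1{k+1}\Big).
\]
The measure $\pi$ is infinite, so $\PP(X_n=k)\to0$ for each $k$. Hence $\E X_n^2\sim dn$ and $\E S_N\sim d\log N$. The constant $d$ in Theorem \ref{thm1}(i), and in the last assertion of Corollary \ref{cor1}, therefore cannot be lowered.

Next let $M=\mathbb R^d$ and $\lambda=\beta(1-\beta)/2$. The solution of $\partial_tu=\frac12\Delta u+\lambda|x|^2(t+1)^{-2}u$ with $u(\cdot,1)=\rho$ is a centered Gaussian. Denote its mass by $m(t)$ and its covariance by $(t+1)b(t)^{-1}\,\mathrm{Id}$. Then $m(1)=1$, $b(1)=2$ and
\[
(t+1)\,b'=-(b-\beta)(b-1+\beta),\qquad\frac{m'}m=\frac{\lambda d}{(t+1)\,b}.
\]
Thus $b(t)\to1-\beta$, and $\E e^{\lambda\Sigma_T}=m(T)=T^{\beta d/2+o(1)}$. So the exponent in \eqref{expM} is optimal.
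\end{exe}

\begin{exe}\label{exe2}
Let $(\psi_k)_{k\ge1}$ be any nonnegative sequence with bounded Ces\`aro means, and set
\[
\Psi(n):=\sum_{k\ge1,\ 2^k\le n}2^k\psi_k.
\]
Then $\sum_{n\le N}\Psi(n)/n^2\le2\sum_{2^k\le N}\psi_k=O(\log N)$. By Theorem \ref{thm2}, there is a subtree of $\Z^2$ on which
\[
\E|X_n|^2\ge\E\|X_n\|^2\ge\kappa\,2^k\psi_k\qquad\text{whenever }n\ge2^k.
\]

Take first $\psi_k=k$ if $k$ is a power of $2$, and $\psi_k=0$ otherwise. Then the order of \eqref{VC} is attained at the corresponding times $n=2^k$, as in \cite{BP}. Moreover $\E|X_n|^2\ge\kappa\sqrt k\,n$ for $2^k\le n\le\sqrt k\,2^k$. Hence, for every $A$, the set $\{n:\E|X_n|^2>An\}$ has upper natural density $1$.

Take instead for $\psi_k$ the exponent of $2$ in the prime factorization of $k$. Then, for every $A$, the same set contains the blocks $[2^k,2^{k+1})$ for all $k$ in an arithmetic progression. Hence it has positive lower logarithmic density, and no single constant in \eqref{diff} works on a set of logarithmic density $1$.
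\end{exe}

\end{document}
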